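# Strong indistinguishability of heavy percolation clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be any closed group of automorphisms of a connected, locally finite graph. We prove a weighted Poincaré inequality *between* the heavy clusters of every $\Gamma$-invariant insertion-tolerant percolation: an equivariant function that varies little along open edges takes nearly equal values on different heavy clusters. This removes both transitivity and unimodularity from the Lyons–Schramm indistinguishability theorem and strengthens its conclusion to strong indistinguishability. In particular, it answers Question 3.17 of Lyons and Schramm and proves the relative indistinguishability theorem anticipated by Hutchcroft and Pan.

## 1. Introduction

### 1.1 Previous results

Lyons and Schramm [LS, Theorem 3.3] proved that if $\Gamma$ is closed, transitive and unimodular, then no invariant property distinguishes the infinite clusters of a $\Gamma$-invariant insertion-tolerant percolation. Aldous and Lyons [AL] extended this to unimodular random networks. On a fixed graph, the best further results known to me are the following.

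- **Without unimodularity.** Light clusters can be distinguishable. Question 3.17 of [LS] asks whether heavy clusters are indistinguishable for every insertion-tolerant process. For Bernoulli percolation, Häggström, Peres and Schonmann [HPS] treated robust properties, and Tang [T] gave a positive answer. Tang explicitly leaves the general case open.

- **Without transitivity.** Hutchcroft and Pan [HP] study clusters that meet a subgroup infinitely often, and write that they expect a relative indistinguishability theorem to hold. They prove that relative uniqueness is equivalent to long-range order under insertion and deletion tolerance, and remark that presumably insertion tolerance suffices.

- **Approximate properties.** Martineau [M] introduced strong indistinguishability, which concerns properties that are only asymptotically constant on clusters. He proved it for Bernoulli percolation on Cayley graphs, using a theorem of Chifan and Ioana [CI], and showed that it is strictly stronger than indistinguishability. By [CI], the two notions agree for non-hyperfinite clusters of factor-of-i.i.d. percolations. Csóka, Mester and Pete [CMP] give quantitative versions for factors of i.i.d. and their weak limits on certain groups.

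- **Weaker tolerance.** El Alami, Pete and Timár [EPT] prove ordinary indistinguishability on Cayley graphs when infinite branches can be moved between clusters.

### 1.2 Setting

Let $G=(V,E)$ be an infinite, connected, locally finite simple graph, with balls $B(x,r)$. Let $\Gamma$ be **any closed subgroup** of $\operatorname{Aut}(G)$, and let $|\Gamma_x|\in(0,\infty)$ be the left Haar measure of the stabilizer of $x$.

Choose representatives $o_i$ of the vertex orbits and numbers $a_i>0$ with sum $1$. Put $a_x=a_i$ for $x\in\Gamma o_i$, and define the *weights*
$$m(x)=a_x|\Gamma_x|,\qquad m(K)=\sum_{x\in K}m(x).$$
The ratios $m(y)/m(x)$ are $\Gamma$-invariant. A set $K$ is **heavy** if $m(K)=\infty$, and **light** otherwise. For transitive $\Gamma$ this is the definition in [LS]. If $\Gamma$ is also unimodular, heavy means infinite. Throughout, $\rho$ is a random vertex, independent of everything else, that equals $o_i$ with probability $a_i$.

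Let $I=E$ (bond percolation) or $I=V$ (site percolation). An *invariant percolation* is a $\Gamma$-invariant probability measure $\mathbb P$ on $\Omega=\{0,1\}^I\times\Xi$. Here $\Xi$ is a measurable space, possibly a single point, on which $\Gamma$ acts by measurable maps. We write $(\sigma,\xi)$ for a point of $\Omega$ and call $\xi$ the *scenery*.

Let $\omega$ be the set of open edges. In the site case, these are the edges with both endpoints open. Clusters are the components of $(V,\omega)$. We write $C(x)$ for the cluster of $x$, $x\leftrightarrow y$ for $C(x)=C(y)$, and $N$ for the number of heavy clusters.

For finite $J\subset I$, let $\Pi_J:\Omega\to\Omega$ set the coordinates in $J$ to $1$. The percolation is **insertion tolerant** if $\mathbb P(A)=0$ implies $\mathbb P(\Pi_J^{-1}A)=0$ for every finite $J$. This restates the definition in [LS].

A **field** is a family $f=(f(x))_{x\in V}$ of real random variables that is equivariant: $f(\gamma x)\circ\gamma=f(x)$ a.s. for all $\gamma\in\Gamma$ and $x\in V$. Let $\mathcal H$ be the Hilbert space of fields with $\|f\|^2=\mathbb E f(\rho)^2<\infty$.

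For $xy\in E$, put
$$c(x,y)=\min\Big\{\frac{m(x)}{\deg x},\frac{m(y)}{\deg y}\Big\},\qquad p(x,y)=\frac{c(x,y)}{m(x)},$$
and let both vanish on non-edges. Then $p$ is $\Gamma$-invariant and $\sum_y p(x,y)\le1$. The **energy** of a field is
$$\mathcal E(f)=\tfrac12\,\mathbb E\sum_{y:\,\rho y\in\omega}p(\rho,y)\big(f(\rho)-f(y)\big)^2 .$$
It measures only the variation of $f$ within clusters.

### 1.3 New results

**Theorem 1.** Let $\mathbb P$ be an invariant insertion-tolerant percolation. For all $x,y\in V$ there is a random variable $W_{xy}\ge0$, a.s. positive on the event that $C(x)$ and $C(y)$ are both heavy, such that
$$\mathbb E\big[W_{xy}\,(f(x)-f(y))^2\big]\le \mathcal E(f)\qquad\text{for every }f\in\mathcal H. \tag{1}$$

The essential point is that $W_{xy}$ does not depend on $f$.

**Corollary 2.** Let $\mathbb P$ be an invariant insertion-tolerant percolation.

**(a) Indistinguishability.** Let $\mathcal A\subset 2^V\times\Omega$ be measurable and invariant under the diagonal action of $\Gamma$. Almost surely, either all heavy clusters $C$ satisfy $(C,\sigma,\xi)\in\mathcal A$, or none does.

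**(b) Strong indistinguishability.** Let $f_n$ be $\{0,1\}$-valued fields such that $\mathbb P(xy\in\omega,\ f_n(x)\ne f_n(y))\to0$ for every edge $xy$. Then for all $x,y\in V$,
$$\mathbb P\big(C(x)\text{ and }C(y)\text{ are heavy},\ f_n(x)\ne f_n(y)\big)\to0 .$$

**(c) Relative version.** Suppose that $G$ is a Cayley graph of a finitely generated group and $\Gamma$ is any subgroup of that group. Then a.s. the heavy clusters are exactly those containing infinitely many elements of $\Gamma$. Thus (a) and (b) hold for these clusters.

**Corollary 3.** Let $\mathbb P$ be an invariant insertion-tolerant percolation, let $\Gamma$ be noncompact, and let $O$ be a vertex orbit. Then
$$\inf_{x,y\in O}\mathbb P(x\leftrightarrow y)>0\quad\Longleftrightarrow\quad \mathbb P(N=1)>0 .$$

Corollary 2(a) answers [LS, Question 3.17] in full. Theorem 1 and Corollary 2(b) are, to my knowledge, new even for a group acting on its own Cayley graph, since no relation to an i.i.d. process is assumed. Corollaries 2(c) and 3 confirm the two expectations of [HP] recalled above.

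The restriction to heavy clusters is optimal. Add i.i.d. uniform $[0,1]$ vertex labels to the scenery. Let $f=-1$ on heavy clusters, and on a light cluster let $f$ be the largest label among its vertices of maximal weight. Then $\mathcal E(f)=0$, and $f$ separates any two distinct clusters that are not both heavy.

We deduce Theorem 1 from a result that needs no tolerance assumption. For finite $J\subset I$ and $s\in\{0,1\}^J$, we use the following notation.

- $\Pi_{J,s}$ sets $\sigma_J$ equal to $s$.
- $\mathcal G_J$ is the $\sigma$-field generated by $\xi$ and the coordinates outside $J$.
- $\pi_{J,s}=\mathbb P(\sigma_J=s\mid\mathcal G_J)$.
- $F_J$ is $J$ in the bond case, and the set of edges incident to $J$ in the site case.

Call a set **thick** if, for some $\varepsilon>0$, it contains infinitely many vertices of weight at least $\varepsilon$. A cluster is **branching** if deleting some finite set of vertices leaves at least three thick components.

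Two clusters $C,C'$ are **mergeable** if there are $J,s$ with $\pi_{J,s}>0$ such that some heavy component of $C\setminus F_J$ and some heavy component of $C'\setminus F_J$ lie in one cluster after applying $\Pi_{J,s}$.

**Theorem 4.** For any invariant percolation and all $x,y\in V$, inequality (1) holds with some $W_{xy}\ge0$ that is a.s. positive on the event that $C(x)$ and $C(y)$ are branching and mergeable.

### 1.4 Method and credits

We choose a sparse independent set $Z$ of edges and find an expanding subgraph of $\omega\setminus Z$ inside each branching cluster. This subgraph is unaffected by changes of the configuration inside $Z$. The main new step, Proposition 5.1, uses this to bound the conditional variance of any field under a finite resampling by its energy. It replaces the random walk and pivotal edges of [LS].

Using a spectral gap in this way is in the spirit of Popa's rigidity method as applied in [CI]. Section 3 adapts arguments of Newman and Schulman [NS] and of [LS, Propositions 3.9–3.10]. The deletion procedure in Lemma 4.1 comes from Benjamini, Lyons and Schramm [BLS]. Lemma 4.2 uses a weighted form of the Burton–Keane count [BK]. The principle behind it, that three nonvanishing ends force nonamenability, is due to Chen, Terlov and Tserunyan [CTT]; see also [TT].

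We prove all of these ingredients in the form needed. The only result we import from the percolation literature is the mass-transport principle.

## 2. Mass transport

The general mass-transport principle ([BLPS]; [LP, Theorem 8.7]) states that for diagonally $\Gamma$-invariant $\Phi:V^2\to[0,\infty]$ and $u,w\in V$,
$$\sum_{z\in\Gamma w}\Phi(u,z)=\sum_{y\in\Gamma u}\Phi(y,w)\,|\Gamma_y|/|\Gamma_w|.$$
Take $u=o_i$ and $w=o_j$, multiply by $a_i$, and sum over $i,j$. For every equivariant random $\varphi:V^2\to[0,\infty]$, this gives
$$\mathbb E\sum_y\varphi(\rho,y)=\mathbb E\sum_y\varphi(y,\rho)\frac{m(y)}{m(\rho)}. \tag{2}$$
Everything in this section remains valid after adding independent i.i.d. labels to the probability space.

Since $c$ is symmetric, (2) gives, for equivariant $X\ge0$,
$$\mathbb E\sum_y p(\rho,y)X(\rho,y)=\mathbb E\sum_y p(\rho,y)X(y,\rho). \tag{3}$$
This extends by linearity to absolutely integrable $X$.

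Next consider an equivariant family of disjoint finite sets, called *cells*, and let $K(x)$ be the cell containing $x$. If a field $g\ge0$ vanishes outside the cells, then
$$\mathbb E g(\rho)=\mathbb E\Big[\mathbf 1_{\{\rho\text{ is in a cell}\}}\frac{\sum_{x\in K(\rho)}g(x)m(x)}{m(K(\rho))}\Big]. \tag{4}$$
To see this, apply (2) with $\varphi(x,y)=g(x)m(y)/m(K(x))$ for $y\in K(x)$, and $\varphi=0$ otherwise.

We write $C\setminus F$ for deletion of edges and $C-K$ for deletion of vertices. A finite deletion from a connected, locally finite graph leaves finitely many components. So if the graph is heavy, or thick, one of these components is too.

**Lemma 2.1.** Consider any invariant percolation and an equivariant random set $S\subset V$. Almost surely:

(a) If a cluster $C$ meets $S$ and $F\subset E$ is finite, then every heavy component of $C\setminus F$ contains infinitely many vertices of $S$.

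(b) Every heavy cluster is thick.

*Proof.* (a) Let each vertex whose cluster meets $S$ divide unit mass equally among its nearest vertices of $S$, in the graph metric of $\omega$. Call this transport $\varphi$. By (2) and equivariance, a.s.
$$\sum_z\varphi(z,v)m(z)<\infty\qquad\text{for every }v\in V.$$
Let $K$ be a component of $C\setminus F$ with $K\cap S$ finite. A nearest vertex of $S$ to $z\in K$ either belongs to $K\cap S$, or is also a nearest vertex of $S$ to an endpoint of an edge of $F$. So all the mass from $K$ goes to a finite set. Summing the display over that set gives $m(K)<\infty$.

(b) A cluster that is not thick has a finite nonempty set of vertices of maximal weight. Apply (a) to the union of these sets, with $F=\emptyset$. ∎

For an integer $r\ge1$, let $T_r(x)$ be the ball of radius $r$ about $x$ in the metric of $\omega$. Call $x$ an **$r$-fork** if $C(x)-T_r(x)$ has at least three components that each contain infinitely many vertices of weight at least $m(x)/r$. The set of $r$-forks is equivariant. Every vertex of a branching cluster is an $r$-fork for all large $r$.

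## 3. Insertion tolerance forces branching

In this section $\mathbb P$ is insertion tolerant. If $\Gamma$ is compact, then $m(V)=\sum_i a_i|\Gamma|<\infty$, so there are no heavy clusters. If $\Gamma$ is noncompact, every vertex orbit is infinite, because stabilizers are compact.

**Lemma 3.1.** Suppose $\Gamma$ is noncompact. If $A$ is an invariant event determined by $\sigma$, then $\Pi_J^{-1}A=A$ up to a null set, for every finite $J$.

*Proof.* Approximate $A$ by cylinder events. Since orbits are infinite and $G$ is locally finite, each cylinder can be translated so that it does not involve $J$. This does not change the error of approximation. Hence $A$ agrees a.s. with some $A'\in\mathcal G_J$. Now $\Pi_J^{-1}A'=A'$, and $\Pi_J^{-1}(A\triangle A')$ is null by insertion tolerance. ∎

**Lemma 3.2.** Almost surely $N\in\{0,1,\infty\}$, and if $N=\infty$, then every heavy cluster is branching.

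*Proof.* We may assume that $\Gamma$ is noncompact. By Lemma 3.1, a.s. $N\circ\Pi_J=N$ for all finite $J$. Each cluster after an insertion is a finite union of old clusters. So if $2\le N<\infty$, joining two heavy clusters strictly decreases $N$. This proves the first assertion.

By insertion tolerance, a.s. the conclusion of Lemma 2.1(a), with $S$ the set of $r$-forks, holds in $\Pi_J\sigma$ for every $r$ and $J$. Fix such a $\sigma$ that also satisfies Lemma 2.1(b). Suppose that $N=\infty$ and that $C$ is heavy but not branching.

Choose $J$ so that, in the open graph $\omega'$ of $\Pi_J\sigma$, one cluster $C'$ contains $C$ and two other heavy $\omega$-clusters. Let $F$ be the finite set of edges of $C'$ that are not in $\omega$. Choose a finite set $K\subset C'$ that is connected in $\omega'$ and contains all endpoints of $F$. Each of the three heavy clusters contributes a thick component of $C'-K$. So $C'$ is branching and contains an $r$-fork of $\omega'$ for some $r$.

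The number of thick components of $C-K$ is at most two and is nondecreasing in $K$. Enlarge $K$, keeping it finite and connected, so that this number is as large as possible.

Suppose that $z\in C$ is an $r$-fork of $\omega'$ whose ball $T$ of radius $r$ in $\omega'$ avoids $K$. Then $T$ lies in a single component $D$ of $C-K$. Since $K$ is connected, at least two thick components of $C'-T$ avoid $K$. They are adjacent to $T$, so they are components of $D-T$. Thus $C-(K\cup T)$ has more thick components than $C-K$, which is impossible.

Therefore $C$ contains only finitely many $r$-forks of $\omega'$. But $C$ is a heavy component of $C'\setminus F$. This contradicts Lemma 2.1(a). ∎

## 4. Expanding cores

In Sections 4 and 5, $\mathbb P$ is an arbitrary invariant percolation.

Let $t\in\{1/2,1/3,\dots\}$ and $\kappa=t^2/2$. Enlarge the probability space by the following independent randomness:

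- a set $Z\subset E$ containing each edge independently with probability $t$;
- i.i.d. fair bits $\beta=(\beta_n(x))_{n\ge0,\,x\in V}$.

Write $\mathbb P_t$ for the resulting measure, and put $\eta=\omega\setminus Z$. Conditional probabilities given $\sigma$ are always defined by integrating over $(Z,\beta)$.

**Lemma 4.1.** There are a set $S\subset V$, called the *core*, and a set $Y\subset\eta$, both equivariant measurable functions of $(\eta,\beta)$, with the following properties.

(i) Almost surely, every finitely supported $u:V\to\mathbb R$ satisfies
$$\kappa\sum_{x\in S}u(x)^2m(x)\le\sum_{xy\in\eta}c(x,y)\big(u(x)-u(y)\big)^2,$$
where the last sum is over unoriented edges.

(ii) Every component of $(V,\eta\setminus Y)$ that meets $V\setminus S$ is finite.

(iii) For each edge $e$, $\mathbb P_t(e\in Y)\to0$ as $t\to0$.

*Proof.* For finite $K\subset U\subset V$, let $\partial_UK$ be the set of $\eta$-edges from $K$ to $U\setminus K$, and let $c(\partial_UK)$ be the sum of $c$ over these edges.

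Start with $S_0=V$. At stage $n$, the *candidates* are the finite components of the subgraph of $G$ induced by $\{x:\beta_n(x)=1\}$. Obtain $S_{n+1}$ from $S_n$ by removing every candidate $K\subset S_n$ with
$$c(\partial_{S_n}K)<t\,m(K),$$
and put the edges $\partial_{S_n}K$ of each removed $K$ into $Y$. Let $S=\bigcap_nS_n$.

Every $\eta$-edge leaving a removed set is put into $Y$ at that stage or an earlier one. This proves (ii).

If $x$ belongs to a set $K$ removed at stage $n$, let $b(x)=\sum_{y:\,xy\in\partial_{S_n}K}p(x,y)$. Let $b=0$ on $S$. Each removed set satisfies $\sum_{x\in K}b(x)m(x)<t\,m(K)$. So (4) gives $\mathbb E_t b(\rho)\le t$, and hence $\mathbb E_t b(x)\le t/a_x$. If $xy\in Y$, then $b(x)\ge p(x,y)$ or $b(y)\ge p(y,x)$. Markov's inequality now gives (iii).

Almost surely every finite nonempty $G$-connected set $K$ is a candidate infinitely often. If $K\subset S$, then $\partial_{S_n}K=\partial_SK$ for large $n$. Since $K$ is never removed,
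$$c(\partial_SK)\ge t\,m(K).$$
Summing over $G$-components extends this to all finite $K\subset S$. Apply it to $K=\{x\in S:u(x)^2>\lambda\}$ and integrate over $\lambda>0$. With $\sum'$ denoting a sum over $\eta$-edges inside $S$, we get
$$t\sum_Su^2m\le{\sum}'c(x,y)|u(x)^2-u(y)^2|\le\Big({\sum}'c(x,y)(u(x)-u(y))^2\Big)^{1/2}\Big(2\sum_Su^2m\Big)^{1/2}.$$
The last step uses Cauchy–Schwarz and $\sum_yc(x,y)\le m(x)$. This proves (i). ∎

**Lemma 4.2.** Almost surely, for every branching cluster $C$ there is $t$ such that $\mathbb P_t(S\cap C\ne\emptyset\mid\sigma)>0$.

*Proof.* Let $V_0$ be the union of the clusters for which this conditional probability vanishes for every $t$. It is an equivariant function of $\sigma$. If the lemma fails, there is $r$ such that $\rho$ is an $r$-fork in $V_0$ with positive probability.

Give the vertices new independent uniform labels. *Select* each $r$-fork $x\in V_0$ whose label is the smallest in $B(x,2r)$. The balls $T_r(x)$ of selected vertices are disjoint, and
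$$\alpha:=\mathbb P(\rho\text{ is selected})>0.$$
Fix $0<\delta<\alpha/r$, and independently *mark* each vertex with probability $\delta$. Almost surely every selected $x$ has a triple of *witnesses*: three marked vertices of weight at least $m(x)/r$ in distinct components of $C(x)-T_r(x)$.

For each $t$, a.s. $S\cap V_0=\emptyset$. So the components of $\eta\setminus Y$ in $V_0$ are finite, by Lemma 4.1(ii). Take them as cells. Call a selected vertex $x$ *good* if its cell contains $T_r(x)$ and some triple of witnesses.

The ball and a triple of witnesses lie in a finite connected subgraph of $\omega$ that does not depend on $t$. Each fixed edge lies in $Z\cup Y$ with probability tending to $0$. Hence
$$\mathbb P_t(\rho\text{ is good})\to\alpha\qquad(t\to0). \tag{5}$$

We claim that for every cell $K$ and every $\lambda>0$,
$$\#\{x\in K\text{ good}:m(x)>\lambda\}\le\#\{y\in K\text{ marked}:m(y)>\lambda/r\}. \tag{6}$$
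Assume that the left side is nonzero. In the finite connected graph induced by $\omega$ on $K$, contract the ball $T_r(x)$ for each $x$ counted on the left. Take a minimal subtree containing the images of all vertices counted on the right. Every leaf of this tree is such an image.

The contracted balls are connected and disjoint, so each contracted vertex separates the images of its three witnesses from one another. It therefore belongs to the tree and has degree at least three there. A finite tree has at least as many leaves as vertices of degree at least three. This proves (6).

Integrating (6) over $\lambda$ shows that the good vertices of a cell have total weight at most $r$ times that of its marked vertices. By (4),
$$\mathbb P_t(\rho\text{ is good})\le r\delta<\alpha$$
for every $t$. This contradicts (5). ∎

For $v\in V$ and finite $F\subset E$, define
$$q_{v,F,t}=\mathbb P_t(F\subset Z,\ v\in S\mid\sigma).$$
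When $F\subset Z$, we have $\eta=(\omega\setminus F)\setminus Z$. Hence **$q_{v,F,t}$ is a function of $\omega\setminus F$**.

**Lemma 4.3.** Almost surely, for every branching cluster $C$, every finite $F\subset E$ and every heavy component $K$ of $C\setminus F$, there are $v\in K$ and $t$ with $q_{v,F,t}>0$.

*Proof.* Let $E_r(x)$ be the set of edges with both endpoints in $B(x,r)$. Call $x$ *$(r,t)$-fatal* if
$$\mathbb P_t\big(E_r(x)\subset Z,\ S\cap C(x)\ne\emptyset\mid\sigma\big)=0.$$
For each $r$, $t$ and $i$, the $(r,t)$-fatal vertices in $\Gamma o_i$ form an equivariant set, to which Lemma 2.1(a) applies.

Given $C$, take $t$ from Lemma 4.2. Suppose that $C$ contains an $(r,t)$-fatal vertex. Since $C$ is heavy, it contains infinitely many in the same orbit. Infinitely many of these have pairwise disjoint sets $E_r(x)$, all of the same size. Given $\sigma$, a.s. one of these sets is contained in $Z$. By the definition of fatal, $\mathbb P_t(S\cap C\ne\emptyset\mid\sigma)=0$, contrary to the choice of $t$.

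So $C$ has no $(r,t)$-fatal vertex, for any $r$. Choosing $x\in C$ and $r$ with $F\subset E_r(x)$ gives
$$\mathbb P_t(F\subset Z,\ S\cap C\ne\emptyset\mid\sigma)>0.$$
By Lemma 2.1(a) applied to the core, and Fubini's theorem, conditionally a.s. $S$ meets $K$ whenever it meets $C$. Since $K$ is countable, some $v\in K$ has $q_{v,F,t}>0$. ∎

## 5. Energy bounds conditional variance

**Proposition 5.1.** Let $J\subset I$ be finite and $F=F_J$. For all $v\in V$, all $t$ and all $f\in\mathcal H$,
$$\frac{a_vt^2}{2}\;\mathbb E\Big[q_{v,F,t}\,\big(f(v)-\mathbb E[f(v)\mid\mathcal G_J]\big)^2\Big]\le\mathcal E(f).$$

*Proof.* We work under $\mathbb P_t$ and drop the subscript. Let $\widehat{\mathcal H}\supset\mathcal H$ be the Hilbert space of square-integrable fields on the enlarged space. Let $\mathcal G$ be generated by $\mathcal G_J$, $Z$ and $\beta$, and write $QX=X-\mathbb E[X\mid\mathcal G]$. Since $\eta=(\omega\setminus F)\setminus Z$ on $\{F\subset Z\}$,
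$$\mathbf 1_{\{F\subset Z\}}X\text{ is }\mathcal G\text{-measurable whenever }X\text{ is a function of }(\eta,\beta). \tag{7}$$

**Step 1: two actions of the same operators.** For a function $u$ on $V$, put
$$Lu(x)=\sum_{y:\,xy\in\eta}p(x,y)\big(u(x)-u(y)\big),\qquad Mu=Lu-\kappa\mathbf 1_Su .$$

For a fixed realization, these formulas define bounded self-adjoint operators on $\ell^2(V,m)$. The quadratic form of $L$ is the right side of Lemma 4.1(i). Hence a.s.
$$0\le L\le2\quad\text{and}\quad0\le M\le2\qquad\text{on }\ell^2(V,m). \tag{8}$$

The same formulas map fields to fields. By Cauchy–Schwarz and (3), they define bounded self-adjoint operators on $\widehat{\mathcal H}$, and
$$\langle h,Lh\rangle=\tfrac12\,\mathbb E\sum_{y:\,\rho y\in\eta}p(\rho,y)\big(h(\rho)-h(y)\big)^2.$$
Thus $0\le L\le2$ and $-1\le M\le2$ on $\widehat{\mathcal H}$. Also $\langle f,Lf\rangle\le\mathcal E(f)$, because $\eta\subset\omega$.

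The operator $M$ need not be nonnegative on $\widehat{\mathcal H}$. We show next that resampling $J$ does not affect its negative spectral part.

Define a bounded operator $\Lambda:\widehat{\mathcal H}\to L^2$ and a closed $L$-invariant subspace by
$$\Lambda h=\mathbf 1_{\{F\subset Z\}}\,Q(h(v)),\qquad \mathcal H_0=\{h\in\widehat{\mathcal H}:\Lambda L^kh=0\text{ for all }k\ge0\}.$$
Let $\psi(\lambda)=\min\{\lambda,0\}$.

**Step 2: $\psi(M)h\in\mathcal H_0$ for every $h\in\widehat{\mathcal H}$.** Call $h$ *local* if, for some $R$, each $h(z)$ is measurable with respect to $\xi$, $Z$, $\beta$ and the coordinates of $\sigma$ in $B(z,R)$. Local fields are dense. Indeed, the conditional expectations of the $h(z)$ on these $\sigma$-fields form a field, and it converges to $h$ as $R\to\infty$ by martingale convergence and dominated convergence.

So we may assume that $h$ is local. Then $Q(h(z))=0$ for all $z$ outside a deterministic finite set $U$.

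Fix $k\ge0$. For a real polynomial $g$, put $A=L^kg(M)$. Then
$$Ah(v)=\sum_zA(v,z)h(z),$$
where the coefficients $A(v,z)$ are functions of $(\eta,\beta)$ that vanish outside a deterministic ball about $v$. The same coefficients describe the action of $A$ on $\ell^2(V,m)$. By (8), that action has norm at most $2^k\sup_{[0,2]}|g|$. Applying it to the indicator of $z$ gives
$$|A(v,z)|\le2^k\sqrt{m(z)/m(v)}\;\sup_{[0,2]}|g|\qquad\text{a.s.}$$
By (7), the coefficients can be taken out of the conditional expectation:
$$\Lambda Ah=\sum_{z\in U}\mathbf 1_{\{F\subset Z\}}A(v,z)\,Q(h(z)).$$
Therefore
$$\|\Lambda L^kg(M)h\|_2\le\Big(2^k\sum_{z\in U}\sqrt{m(z)/m(v)}\,\|h(z)\|_2\Big)\sup_{[0,2]}|g|. \tag{9}$$
The factor in parentheses does not depend on $g$.

Choose polynomials $g_n\to\psi$ uniformly on $[-1,2]$. Then $g_n(M)h\to\psi(M)h$ in $\widehat{\mathcal H}$, while $\sup_{[0,2]}|g_n|\to0$. By (9), $\Lambda L^k\psi(M)h=0$. This holds for every $k$, which completes Step 2.

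**Step 3: conclusion.** Write $f=f_0+f_1$ with $f_0\in\mathcal H_0$ and $f_1\perp\mathcal H_0$. Since $M\ge\psi(M)$, Step 2 gives
$$\langle f_1,Mf_1\rangle\ge\langle f_1,\psi(M)f_1\rangle=0 .$$
Since $L$ is self-adjoint and preserves $\mathcal H_0$, we have $\langle f,Lf\rangle=\langle f_0,Lf_0\rangle+\langle f_1,Lf_1\rangle$. As $L\ge0$, it follows that
$$\kappa\|\mathbf 1_Sf_1\|^2\le\langle f_1,Lf_1\rangle\le\langle f,Lf\rangle\le\mathcal E(f). \tag{10}$$

The event $B=\{F\subset Z,\ v\in S\}$ belongs to $\mathcal G$, by (7). Also $\Lambda f=\Lambda f_1$. Hence
$$\mathbb E\big[\mathbf 1_B\,(Q(f(v)))^2\big]=\mathbb E\big[\mathbf 1_B\,(Q(f_1(v)))^2\big]\le\mathbb E\big[\mathbf 1_Bf_1(v)^2\big]\le a_v^{-1}\|\mathbf 1_Sf_1\|^2 .$$
Finally, $(Z,\beta)$ is independent of $(\sigma,\xi)$, so $Q(f(v))=f(v)-\mathbb E[f(v)\mid\mathcal G_J]$. Integrating out $(Z,\beta)$ on the left replaces $\mathbf 1_B$ by $q_{v,F,t}$. Combining this with (10) proves the proposition. ∎

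## 6. Proofs of the theorems

Let $X=(X_f)_{f\in\mathcal H}$ be a family of random variables on $\Omega$. Say that $X$ is **controlled on** an event $A$ if there is a random variable $0\le W\le1$, a.s. positive on $A$, such that $\mathbb E[WX_f^2]\le\mathcal E(f)$ for all $f$. We use four rules.

**(R1)** If $X$ is controlled on each of $A_1,A_2,\dots$, then it is controlled on their union. Use the weight $\sum_n2^{-n}W_n$.

**(R2)** If $X$ is controlled on $A$ and $X'$ on $A'$, then $X\pm X'$ is controlled on $A\cap A'$. Use the weight $\frac14\min\{W,W'\}$.

**(R3)** $f(x)-f(y)$ is controlled on $\{x\leftrightarrow y\}$. For an edge $xy$, the weight $\frac12a_xp(x,y)\mathbf 1_{\{xy\in\omega\}}$ gives control on $\{xy\in\omega\}$. Now apply (R2) along each finite path, and (R1) over all paths.

**(R4)** Let $\Pi=\Pi_{J,s}$ and $\pi=\pi_{J,s}$. If $X$ is controlled on $A$, then $X\circ\Pi$ is controlled on $\{\pi>0\}\cap\Pi^{-1}A$.

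To prove (R4), let $g\ge0$ be a random variable. Then $g\circ\Pi$ is $\mathcal G_J$-measurable and equals $g$ on $\{\sigma_J=s\}$. So
$$\mathbb E[\pi\cdot(g\circ\Pi)]=\mathbb E[\mathbf 1_{\{\sigma_J=s\}}\,g]\le\mathbb E g .$$
In particular, $\Pi$ pulls null sets back to null sets within $\{\pi>0\}$. Taking $g=WX_f^2$ shows that the weight $\pi\cdot(W\circ\Pi)$ works.

**Proof of Theorem 4.** Fix $J$ and $s$, and use the notation of (R4). For $v\in V$, put
$$A_v=\bigcup_t\{q_{v,F_J,t}>0\},\qquad R_vf=f(v)-\mathbb E[f(v)\mid\mathcal G_J].$$
By Proposition 5.1 and (R1), $R_vf$ is controlled on $A_v$. Both $A_v$ and $\mathbb E[f(v)\mid\mathcal G_J]$ are $\mathcal G_J$-measurable, so they are unchanged by $\Pi$. By (R2) and (R4),
$$f(v)-f(v)\circ\Pi=R_vf-(R_vf)\circ\Pi$$
is controlled on $A_v\cap\{\pi>0\}$.

For any $u,v\in V$, write
$$\begin{aligned}f(x)-f(y)={}&[f(x)-f(u)]+[f(u)-f(u)\circ\Pi]+[f(u)-f(v)]\circ\Pi\\&+[f(v)\circ\Pi-f(v)]+[f(v)-f(y)].\end{aligned}$$
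By the previous paragraph and (R2)–(R4), $f(x)-f(y)$ is controlled on
$$\{\pi>0\}\cap A_u\cap A_v\cap\{x\leftrightarrow u\}\cap\{y\leftrightarrow v\}\cap\Pi^{-1}\{u\leftrightarrow v\}. \tag{11}$$
By (R1), it is controlled on the countable union of these events over $J,s,u,v$.

Suppose that $C(x)$ and $C(y)$ are branching and mergeable. Take $J$, $s$ and heavy components $K$ of $C(x)\setminus F_J$ and $K'$ of $C(y)\setminus F_J$ as in the definition of mergeable. Outside a null set, Lemma 4.3 gives $u\in K$ and $v\in K'$ for which $A_u$ and $A_v$ occur. Then (11) occurs. ∎

**Proof of Theorem 1.** Let $J$ consist of the edges, or in the site case the vertices, of a path from $x$ to $y$. Let $s\equiv1$.

The event $A=\{\pi_{J,s}=0\}$ belongs to $\mathcal G_J$, and $A\cap\{\sigma_J=s\}$ is null. The preimage of this null set under $\Pi_J$ is $A$. So insertion tolerance gives $\pi_{J,s}>0$ a.s.

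Suppose that $C(x)$ and $C(y)$ are distinct and heavy. By Lemma 3.2, a.s. both are branching. Each has a heavy component after $F_J$ is deleted, and $\Pi_J$ puts both clusters inside a single cluster. So they are mergeable, and the proof of Theorem 4 controls $f(x)-f(y)$ on this event.

The case $C(x)=C(y)$ is covered by (R3). Rule (R1) completes the proof. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 2.** (a) The field $f(x)=\mathbf 1\{(C(x),\sigma,\xi)\in\mathcal A\}$ has zero energy. Apply (1) to each of the countably many pairs $x,y$.

(b) By dominated convergence, $\mathcal E(f_n)\to0$. Let $H$ be the event that $C(x)$ and $C(y)$ are heavy. For $\varepsilon>0$, inequality (1) gives
$$\mathbb P\big(H,\ f_n(x)\ne f_n(y)\big)\le\mathbb P(H,\ W_{xy}<\varepsilon)+\mathcal E(f_n)/\varepsilon .$$
Let $n\to\infty$ and then $\varepsilon\to0$.

(c) If $\Gamma$ is finite, there are no clusters of either kind. Assume that $\Gamma$ is infinite. The weight $m$ is constant on the orbit $\Gamma\subset V$, so a cluster containing infinitely many of its elements is heavy.

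Conversely, consider the invariant event that heavy clusters exist but none meets $\Gamma$. Any configuration in this event leaves it after a suitable finite insertion. By Lemma 3.1, the event is null. By (a), a.s. every heavy cluster therefore meets $\Gamma$. By Lemma 2.1(a), it does so infinitely often. ∎

**Proof of Corollary 3.** Suppose that $\alpha=\mathbb P(N=1)>0$. Choose $r$ such that, for $x\in O$,
$$\mathbb P\big(N=1\text{ and the heavy cluster misses }B(x,r)\big)<\alpha/4 .$$
Let $\Pi_x$ open all coordinates in $B(x,r)$. Then for all $x,y\in O$,
$$\mathbb P\big(\Pi_x^{-1}\Pi_y^{-1}\{x\leftrightarrow y\}\big)\ge\alpha/2 .$$
By absolute continuity, for each $\varepsilon>0$ there is $\delta>0$ such that $\mathbb P(\Pi_x^{-1}A)\ge\varepsilon$ implies $\mathbb P(A)\ge\delta$. By invariance, $\delta$ can be chosen independently of $x\in O$. Applying this twice bounds $\mathbb P(x\leftrightarrow y)$ below uniformly in $x,y\in O$.

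For the converse we use a Hilbert space argument in the manner of Ioana, Kechris and Tsankov [IKT].

First, $m(V)=\infty$. Indeed, $O$ is infinite, so this is clear if $m$ is constant on $O$. Otherwise $m(\gamma x)=\lambda m(x)$ for some $\gamma$, $x$ and $\lambda>1$, and then $m(\gamma^nx)=\lambda^nm(x)$. It follows that an equivariant random set of vertices is a.s. empty or infinite: dividing unit mass from every vertex equally over a finite nonempty set would contradict (2).

Suppose that $\tau_0=\inf_{x,y\in O}\mathbb P(x\leftrightarrow y)>0$. Consider the Hilbert space of random real functions $u$ on the set of clusters, with
$$\|u\|^2=\mathbb E\sum_Cu(C)^2<\infty .$$
The group $\Gamma$ acts on it by linear isometries. It permutes the vectors $u_x(C)=\mathbf 1_{\{x\in C\}}$ for $x\in O$, and
$$\langle u_x,u_y\rangle=\mathbb P(x\leftrightarrow y)\ge\tau_0 .$$
The closed convex hull of these vectors has a unique element $u$ of least norm. This element is $\Gamma$-fixed, and $\|u\|^2\ge\tau_0$. Thus $f(x)=|u(C(x))|$ is a field in $\mathcal H$ of zero energy.

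On the positive-probability event $\{u\ne0\}$, the maximum of $|u|$ is attained on finitely many clusters. If they were all light, the vertices of maximal weight in their union would form a finite nonempty equivariant set. So, a.s. on this event, $|u|$ is positive on some heavy cluster.

By Theorem 1, $|u|$ takes the same value on all heavy clusters. Square summability gives $1\le N<\infty$, and Lemma 3.2 gives $N=1$. ∎
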